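\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{$q$-Gaussian factors in infinitely many variables are not group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{que*}{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}
\maketitle

\begin{abstract}
Let $0<|q|<1$ and let $H$ be a separable infinite-dimensional real Hilbert space. We prove that the $q$-Gaussian factor $\Gamma_q(H)$ is not stably isomorphic to the von Neumann algebra of any discrete group, twisted or not, nor to that of any compact quantum group of Kac type. It is not even bi-embeddable with such an algebra. We also prove that $\Gamma_q(H)$ is strongly $1$-bounded, so it is not a free product of diffuse algebras.
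\end{abstract}

\section*{Introduction}

The $q$-Gaussian algebras $\Gamma_q(H)$ of Bo\.zejko and Speicher \cite{BS91,BS94} deform the free group factors, which are the case $q=0$. For $-1<q<1$ and $\dim H\geq2$ they are II$_1$ factors \cite{Ric}, and they imitate the free case closely. They are strongly solid \cite{Avs}. Wen \cite{Wen} showed that the subalgebra generated by one variable is mixing and singular, and for small $|q|$ it is maximal amenable \cite{PSW}.

When $q=0$, such properties can be traced to two structures: the factor is a group algebra, and it is a free product. When $q\neq0$ neither structure is visible in the generators, and arguments like Wen's have to be carried out on the Fock space. One would like to know whether these structures are absent or only hidden. They are only hidden if $H$ is finite-dimensional and $|q|$ is small enough \cite{GS}. For infinite-dimensional $H$, Caspers \cite{Cas}, building on \cite{BCKW}, proved that $\Gamma_q(H)\not\cong\Gamma_0(H)$, and Ding and Yang \cite{DY} proved that $q$ is an isomorphism invariant. These theorems compare $q$-Gaussian algebras with one another. They leave open whether $\Gamma_q(H)$ is the factor of some other group, or some other free product. We rule out both.

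Let $0<|q|<1$, let $H$ be separable and infinite-dimensional, and put $M=\Gamma_q(H)$. An \emph{amplification} of an algebra $A$ is a nonzero corner of some $\Mat_n\otimes A$. Embeddings are normal.

\begin{thmA}
Let $A$ be the von Neumann algebra of a discrete group, possibly twisted by a $2$-cocycle, or of a compact quantum group of Kac type. If $A$ embeds into an amplification of $M$, then $M$ embeds into no amplification of $A$. In particular, no amplification of $M$ is isomorphic to $A$.
\end{thmA}

\begin{thmB}
The factor $M$ is strongly $1$-bounded: its $1$-bounded entropy $h(M)$ is finite.
\end{thmB}

Theorem A comes from an angle. For two different generators, the cosine of the angle between $x_ix_j$ and $x_jx_i$ is $q$. A comultiplication would place a copy of $M$ across both legs of $M\ot M$. We show that each leg then contributes a factor of at most $|q|$ to this cosine, which gives $|q|\leq q^2$. Theorem B contrasts with the fact that any $N$ of the generators have the maximal microstates free entropy dimension $N$ \cite{MS,Dab}.

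The proof of Theorem A needs infinitely many variables, and the proof of Theorem B gives only an upper bound. We do not settle the following.

\begin{que*}
Is $\Gamma_q(\mathbb R^N)$ a group factor when $q\neq0$ and $N$ is large but finite? Is $h(M)=0$?
\end{que*}

The first II$_1$ factor known not to be a group factor is due to Connes \cite{Con}. Comultiplications were brought to problems of this kind by Popa--Vaes \cite{PV}, Ioana \cite{Io} and Ioana--Popa--Vaes \cite{IPV}. Donvil and Vaes \cite{DV} constructed factors that are not virtually isomorphic to any twisted groupoid algebra. We are not aware of an earlier strongly solid example of a factor that is not stably isomorphic to a twisted group factor.

Several tools are borrowed. Averaging over the generators as in Lemma \ref{est} goes back to \cite{BKS} and is central to \cite{BCKW,Cas,DY}. Lemma \ref{angle} is related to the ordered swap estimate of \cite{DY}. Lemma \ref{coarse} is essentially in \cite{Avs,DP}, and we use it through Popa's spectral gap argument \cite{Po}. Theorem B combines the scale-by-scale covering method of Jung \cite{Ju16} and Hayes--Jekel--Kunnawalkam Elayavalli \cite{HJK} with Maurey's empirical method.

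\section{Preliminaries}

Throughout, $0<|q|<1$ and $C$ denotes a constant depending only on $q$, which may change from line to line. Fix an orthonormal basis $(e_j)_{j\geq1}$ of $H$. We call the $e_j$ \emph{letters} and their tensor products \emph{words}; the empty word is $\Omega$. The $q$-Fock space is the completion of the complex span of the words. Words of different lengths are orthogonal, and
\[
\langle f_1\otimes\cdots\otimes f_n,g_1\otimes\cdots\otimes g_n\rangle=\sum_{\sigma\in S_n}q^{\mathrm{inv}(\sigma)}\prod_k\langle f_k,g_{\sigma(k)}\rangle .
\]
Thus words with different multisets of letters are orthogonal. Let $\ell_j$ and $r_j$ be left and right tensoring by $e_j$, and let $x_j=\ell_j+\ell_j^*$. Then $M$ is generated by the $x_j$, its trace $\tau$ is the vacuum state, and $L^2M$ is the Fock space. For a word $\xi$, let $W(\xi)\in M$ be the element with $W(\xi)\Omega=\xi$.

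We use the following standard facts \cite{BS91,BS94,BKS}.
\begin{itemize}
\item If $\Xi$ multiplies words of length $n$ by $q^n$, then
\begin{equation}\label{rel}
\ell_i^*\ell_j=\delta_{ij}+q\ell_j\ell_i^*,\qquad \ell_i^*r_j=r_j\ell_i^*+\delta_{ij}\Xi,\qquad \Big\|\sum_j\ell_j\ell_j^*\Big\|\leq\frac1{1-|q|}.
\end{equation}
\item (\textbf{Wick formula}) $W(\xi)$ is a linear combination of products $\ell_{i_1}\cdots\ell_{i_k}\ell^*_{i_{k+1}}\cdots\ell^*_{i_n}$, where $e_{i_1},\dots,e_{i_n}$ is a rearrangement of the letters of $\xi$. Right multiplication by $W(\xi)$ has the same form with $r$ in place of $\ell$.
\item (\textbf{Positivity}) Let $q_{ij}=q_{ji}\in[-1,1]$. If each inversion between letters $e_i$ and $e_j$ is given weight $q_{ij}$ instead of $q$, the resulting form is positive semidefinite.
\item (\textbf{Second quantization}) Orthogonal transformations induce trace-preserving automorphisms. For $F\subset\mathbb N$, the conditional expectation $E_F$ onto $M_F=\{x_j:j\in F\}''$ is the projection onto the span of the words with letters indexed by $F$.
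\end{itemize}

\begin{lem}\label{est}
Let $S\subset\mathbb N$ have $N\geq1$ elements.
\begin{enumerate}
\item[(a)] $\|N^{-1}\sum_{j\in S}x_j\otimes x_j^{\op}\|\leq CN^{-1/2}$ in $M\ot M^{\op}$.
\item[(b)] $\|N^{-1}\sum_{j\in S}x_jx_ix_j-qx_i\|_2\leq CN^{-1/2}$ for every $i\in\mathbb N$, and $\|N^{-1}\sum_{j\in S}x_j^2-1\|_2\leq CN^{-1/2}$.
\item[(c)] The $S\times S$ matrix with entry $x_ix_j-qx_jx_i$ in row $j$ and column $i$ has norm at most $C\sqrt N$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), use $\|\sum\ell_j\otimes b_j\|\leq\|\sum\ell_j\ell_j^*\|^{1/2}\|\sum b_j^*b_j\|^{1/2}$ and its adjoint. For (b), note that $x_j^2\Omega=\Omega+e_j\otimes e_j$ and that $x_jx_ix_j\Omega=qe_i+e_j\otimes e_i\otimes e_j$ when $j\neq i$. In each case the last terms are bounded and mutually orthogonal as $j$ varies.

For (c), relations \eqref{rel} give
\[
x_ix_j-qx_jx_i=(\ell_i\ell_j-q\ell_j\ell_i)+(\ell_i^*\ell_j^*-q\ell_j^*\ell_i^*)+(1-q^2)\ell_i\ell_j^*+(1-q)\delta_{ij}.
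\]
Test the matrices with entries $\ell_i\ell_j$, $\ell_j\ell_i$ and $\ell_i\ell_j^*$ on unit vectors $(\xi_i)$ and $(\eta_j)$. We obtain
\[
\sum_{i,j}\langle\ell_j\xi_i,\ell_i^*\eta_j\rangle,\qquad\Big\langle\sum_i\ell_i\xi_i,\sum_j\ell_j^*\eta_j\Big\rangle,\qquad\sum_{i,j}\langle\ell_j^*\xi_i,\ell_i^*\eta_j\rangle .
\]
By Cauchy--Schwarz and \eqref{rel}, these are bounded by $C\sqrt N$, $C\sqrt N$ and $C$. The two matrices made of annihilation operators are the adjoints of the first two.
\end{proof}

A Hilbert bimodule over a tracial algebra $A$ is called \emph{coarse} if it is contained in a multiple of $L^2A\otimes L^2A$. Equivalently, its two actions extend to a normal representation of $A\ot A^{\op}$. Coarseness passes to amplifications and to subalgebras, and a closed span of coarse sub-bimodules is coarse.

\section{Absence of a group structure}

We begin with two facts about the Fock space. Given a partition $\mathbb N=F_0\sqcup F_1\sqcup F_2$, let $\K_{12}$ be the closed span of the words that contain letters from both $F_1$ and $F_2$, and in which every $F_1$-letter precedes every $F_2$-letter. Define $\K_{21}$ symmetrically.

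\begin{lem}\label{angle}
If $a\in M_{F_0\cup F_1}$ and $b\in M_{F_0\cup F_2}$ satisfy $E_{F_0}(a)=E_{F_0}(b)=0$, then $ab\in\K_{12}$ and $ba\in\K_{21}$. The projections onto these spaces satisfy $\|P_{\K_{12}}P_{\K_{21}}\|\leq|q|$.
\end{lem}

\begin{proof}
By separate $\|\cdot\|_2$-continuity of the product, we may take $a=W(\xi)$ and $b=W(\eta)$ for words $\xi,\eta$. Expand $W(\xi)\eta$ by the Wick formula. In a nonzero term every $F_1$-letter of $\xi$ is created, on the left, and no $F_2$-letter of $\eta$ is deleted. Hence $ab\in\K_{12}$, and likewise $ba\in\K_{21}$.

Both spaces split orthogonally according to the numbers $k,l\geq1$ of letters from $F_1$ and $F_2$. Let $\xi\in\K_{12}$ and $\eta\in\K_{21}$ be linear combinations of words with the same $k$ and $l$. Let $\langle\cdot,\cdot\rangle'$ be the positive semidefinite form in which an inversion between an $F_1$-letter and an $F_2$-letter has weight $1$, and all other inversions have weight $q$. A permutation contributing to $\langle\xi,\eta\rangle$ has exactly $kl$ inversions of the first kind. One contributing to $\langle\xi,\xi\rangle$ or $\langle\eta,\eta\rangle$ has none. Therefore
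\[
|\langle\xi,\eta\rangle|=|q|^{kl}|\langle\xi,\eta\rangle'|\leq|q|^{kl}\|\xi\|'\|\eta\|'=|q|^{kl}\|\xi\|\|\eta\|.\qedhere
\]
\end{proof}

Let $\widetilde M=\Gamma_q(H\oplus H)\supset\Gamma_q(H\oplus0)=M$. Let $Q_m$ be the projection of $L^2\widetilde M$ onto the span of the words with at least $m$ letters from the second copy of $H$. It commutes with the left and right actions of $M$.

\begin{lem}\label{coarse}
If $F\subset\mathbb N$ is finite and $q^{2m}|F|<1$, then $Q_mL^2\widetilde M$ is a coarse $M_F$-bimodule.
\end{lem}

\begin{proof}
Let $\xi$ be a word with at least $m$ letters from the second copy. For $a,b\in M_F$ we have $\langle a\xi b,\xi\rangle=\tau(T(a)b)$, where $T(a)=E_{M_F}(W(\xi)^*aW(\xi))$. By the Wick formula, $T$ is a linear combination of compressions to $L^2M_F$ of products
\[
\ell\cdots\ell\;\ell^*\cdots\ell^*\;r\cdots r\;r^*\cdots r^*.
\]
In a nonzero term, the second-copy letters of $W(\xi)^*$ all occur among the $\ell^*$. Move each $\ell^*$ past the $r$'s using \eqref{rel}. An $\ell^*$ from the second copy annihilates $L^2M_F$, so each of them must produce a factor $\Xi$. Since $\Xi$ commutes with creation and annihilation operators up to nonzero scalars, $T=D\Xi^m$ on $L^2M_F$ with $D$ bounded.

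On $L^2M_F$ we have $\|\Xi^m\|_{HS}^2=\sum_n(q^{2m}|F|)^n<\infty$. Thus $T$ is Hilbert--Schmidt, and $a\otimes b^{\op}\mapsto\langle a\xi b,\xi\rangle$ is normal on $M_F\ot M_F^{\op}$. So each such word generates a coarse bimodule, and these words span $Q_mL^2\widetilde M$.
\end{proof}

The next proposition says that $M$ cannot be spread over two tensor copies of itself. Let $B$ be any tracial von Neumann algebra and put $\cN=M\ot M\ot B$. For $\iota=1,2$, let $\mathcal H_\iota$ be the $\cN$-bimodule obtained from $L^2M\otimes L^2M\otimes L^2B$ by replacing the $\iota$-th factor with the coarse bimodule $L^2M\otimes L^2M$.

\begin{prop}\label{main}
Let $e\in\cN$ be a nonzero projection and let $\pi:M\to e\cN e$ be a unital embedding. Then $e\mathcal H_1e$ and $e\mathcal H_2e$ are not both coarse as $\pi(M)$-bimodules.
\end{prop}

\begin{proof}
Suppose that both are coarse. Scale the trace of $\cN$ so that $e$ has trace $1$. Since $M$ is a factor, $\pi$ then preserves the trace. Put $X_j=\pi(x_j)$.

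The space $L^2\cN$ is an orthogonal sum indexed by pairs $(S_1,S_2)$, where $S_\iota$ is the multiset of letters in the $\iota$-th leg. The squared norms of the components of $X_i$ define a probability measure $\Prob_i$ on these pairs.

\medskip\noindent\emph{Step 1. For $\iota=1,2$, we have $\sup_i\Prob_i(|S_\iota|>d)\to0$ as $d\to\infty$.}

Take $\iota=1$ and write $\cN=M\ot D$. Fix $N$. By Lemma \ref{est}(a) and coarseness, the operator $\zeta\mapsto N^{-1}\sum_{j\leq N}X_j\zeta X_j$ has norm at most $CN^{-1/2}$ on $\mathcal H_1$.

Choose a finite set $F$ such that the elements $Y_j=(E_F\otimes\mathrm{id})(X_j)$ satisfy $\|Y_j-X_j\|_2\leq N^{-1/2}$ for $j\leq N$. Let $\Psi(\zeta)=N^{-1}\sum_{j\leq N}Y_j\zeta Y_j$. On $L^2M_F\otimes L^2M_F\otimes L^2D$, the operator $\Psi$ is a compression of the previous one. Choose $m$ as in Lemma \ref{coarse}. It follows that
\begin{equation}\label{small}
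\|\Psi\|\leq CN^{-1/2}\quad\text{on }Q_mL^2\widetilde M\otimes L^2D.
\end{equation}

Let $\alpha_t$ be the automorphism of $\widetilde M\ot D$ induced by the rotation of $H\oplus H$ through the angle $t$. Choose $0<t<\pi/2$ with $\|\alpha_t(X_j)-X_j\|_2\leq N^{-1/2}$ for $j\leq N$. Apply $\alpha_t\circ\pi$ to the first estimate of Lemma \ref{est}(b), and replace the outer factors $\alpha_t(X_j)$ by $Y_j$. This gives
\[
\|\Psi(\alpha_t(X_i))-q\alpha_t(X_i)\|_2\leq CN^{-1/2}\qquad\text{for all }i\in\mathbb N.
\]
Since $\Psi$ commutes with $Q_m\otimes1$ and $q\neq0$, estimate \eqref{small} yields $\|(Q_m\otimes1)\alpha_t(X_i)\|_2\leq CN^{-1/2}$ for all $i$.

On tensors of length $n$ in $L^2M$, the operator $\alpha_t^*Q_m\alpha_t$, compressed to $L^2M$, is multiplication by the probability that a binomial variable with parameters $(n,\sin^2t)$ is at least $m$. There is a $d$ such that this probability exceeds $1/2$ for all $n>d$. Hence $\Prob_i(|S_1|>d)\leq C/N$ for all $i$. The second leg is treated in the same way.

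\medskip\noindent\emph{Step 2. For $F$ finite and $d$ fixed, $\Prob_i(|S_\iota|\leq d,\ S_\iota\subset F)\to0$ as $i\to\infty$.}

Take $\iota=1$ again. For $c\in M$, we have in $\mathcal H_1=L^2M\otimes L^2M\otimes L^2D$
\[
\|(\tau(c^*\,\cdot\,)\otimes\mathrm{id})(X_i)\|_2^2=\langle X_i(c\otimes c^*\otimes1)X_i,\,1\otimes1\otimes1\rangle .
\]
The bounded orthonormal sequence $x_i\otimes x_i^{\op}$ tends to $0$ ultraweakly. By coarseness, the right side therefore tends to $0$. Now sum over an orthonormal basis of the finite-dimensional span of the words of length at most $d$ with letters in $F$.

\medskip\noindent\emph{Step 3. Two of the $X_i$ can be separated.}

Fix $\varepsilon\in(0,1)$. By Step 1, choose $d$ such that the event $\mathcal B=\{|S_1|,|S_2|\leq d\}$ has $\Prob_i(\mathcal B)>1-\varepsilon^2$ for all $i$. Pass to a subsequence along which
\[
w_k=\lim_i\Prob_i(\mathcal B,\ k\in S_1\cup S_2)
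\]
exists for every $k$. Then $\sum_kw_k\leq2d$, so there is a finite set $F_0$ with $\sum_{k\notin F_0}w_k<\varepsilon^2$. By Step 2, all large $i$ satisfy
\begin{equation}\label{fresh}
\Prob_i(\mathcal B,\ S_1\subset F_0\text{ or }S_2\subset F_0)<\varepsilon^2.
\end{equation}
Fix such an $i$. Choose a finite set $F_1$, disjoint from $F_0$, with $\Prob_i(S_1\cup S_2\not\subset F_0\cup F_1)<\varepsilon^2$. Since $\sum_{k\in F_1}w_k<\varepsilon^2$, we can then choose $j>i$ that satisfies \eqref{fresh} and
\[
\Prob_j(\mathcal B,\ S_1\cup S_2\text{ meets }F_1)<\varepsilon^2 .
\]
Let $F_2=\mathbb N\setminus(F_0\cup F_1)$, and put
\[
a=\big((E_{F_0\cup F_1}-E_{F_0})^{\otimes2}\otimes\mathrm{id}\big)(X_i),\qquad
b=\big((E_{F_0\cup F_2}-E_{F_0})^{\otimes2}\otimes\mathrm{id}\big)(X_j).
\]
Then $\|a\|,\|b\|\leq C$, and our choices give $\|a-X_i\|_2,\|b-X_j\|_2\leq\sqrt3\,\varepsilon$. So $ab$ and $ba$ lie within $C\varepsilon$ of the unit vectors $X_iX_j$ and $X_jX_i$.

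Approximate $X_i$ and $X_j$ by bounded elements of the algebraic tensor product and apply Lemma \ref{angle} in each leg. This shows that
\[
ab\in\K_{12}\otimes\K_{12}\otimes L^2B,\qquad ba\in\K_{21}\otimes\K_{21}\otimes L^2B .
\]
By the same lemma, the product of the projections onto these two spaces has norm at most $q^2$. On the other hand, $\langle X_iX_j,X_jX_i\rangle=\langle e_i\otimes e_j,e_j\otimes e_i\rangle=q$. Thus $|q|\leq q^2+C\varepsilon$ for every $\varepsilon$, which is impossible.
\end{proof}

Say that a tracial algebra $(A,\tau)$ \emph{admits a comultiplication} if there are a tracial algebra $B_0$ and a trace-preserving unital embedding $\Delta:A\to A\ot A\ot B_0$ with the following property. For $\iota=1,2$, let $D_\iota$ be the tensor product of the two factors other than the $\iota$-th. Then $E_{D_\iota}(\Delta(a))=\tau(a)1$ for all $a\in A$, and $\Delta(A)D_\iota$ spans an ultraweakly dense subspace.

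For $A=L(G)$, take $B_0=\mathbb C$ and $\Delta(u_g)=u_g\otimes u_g$. For a twisted group algebra $L_\omega(G)$, take $B_0=L_{\bar\omega}(G)$, with canonical unitaries $v_g$, and $\Delta(u_g)=u_g\otimes u_g\otimes v_g$. For a compact quantum group of Kac type, take $B_0=\mathbb C$. The two conditions are then the invariance of the Haar trace and the cancellation property. So Theorem A is a case of the following.

\begin{thm}\label{nogroup}
Suppose that $A$ admits a comultiplication and embeds into an amplification of $M$. Then $M$ embeds into no amplification of $A$.
\end{thm}

\begin{proof}
We first recall Fell's absorption principle. Let $\mathcal H$ be any $D_\iota$-bimodule. Regard $(L^2A\otimes L^2A)\otimes\mathcal H$ as a bimodule over $A\ot A\ot B_0$, with the $\iota$-th leg acting on the coarse part. For $\eta\in\mathcal H$ and $a,b\in A$,
\[
\langle\Delta(a)(1\otimes1\otimes\eta)\Delta(b),\,1\otimes1\otimes\eta\rangle=\tau(a)\tau(b)\|\eta\|^2 .
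\]
By the density condition and its adjoint, the vectors $1\otimes1\otimes\eta$ generate the whole space as a $\Delta(A)$-bimodule. Hence this $\Delta(A)$-bimodule is coarse.

Now suppose that $A\subset f(\Mat_m\otimes M)f$ and $M\subset p(\Mat_n\otimes A)p$. Compose the second inclusion with $\mathrm{id}\otimes\Delta$, and then apply the first inclusion in both legs. We obtain an embedding $\pi$ of $M$ into a corner $e\cN e$, where
\[
\cN=M\ot M\ot B,\qquad B=\Mat_n\otimes\Mat_m\otimes\Mat_m\otimes B_0 .
\]
The space $L^2M\otimes L^2M\otimes L^2\Mat_m$ is a coarse $(\Mat_m\otimes M)$-bimodule, so its corner by $f$ is a coarse $A$-bimodule. Consequently, apart from the factor $L^2\Mat_n$, the corner of $\mathcal H_\iota$ by $f\otimes f$ is contained in a multiple of a bimodule of the kind considered above. It is therefore coarse over $\Delta(A)$. Amplifying by $\Mat_n$ and restricting to $M$, we find that $e\mathcal H_\iota e$ is coarse over $\pi(M)$ for $\iota=1,2$. This contradicts Proposition \ref{main}.
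\end{proof}

\begin{rem}
The hypothesis $q\neq0$ enters twice: in Step 1, where $X_i$ is an approximate eigenvector with the nonzero eigenvalue $q$, and in the final inequality. For $q=0$ the comultiplication of $L(\mathbb F_\infty)$ shows that Proposition \ref{main} fails.
\end{rem}

\begin{cor}
No finite-index subfactor or finite-index extension of an amplification of $M$ is a group factor, twisted or not.
\end{cor}

\begin{proof}
By the basic construction, each factor in a finite-index inclusion embeds into an amplification of the other.
\end{proof}

\section{Strong $1$-boundedness}

We recall the $1$-bounded entropy of Jung \cite{Ju07} and Hayes \cite{Ha}, in the form used for infinite tuples in \cite{HJNS}. Norms $\|\cdot\|_p$ on $\Mat_n$ refer to the normalized trace. Put $R=\|x_1\|+1$. For a weak$^*$ neighbourhood $\mathcal O$ of the law of $(x_j)$, let $\Gamma^{(n)}(\mathcal O)$ be the set of sequences of self-adjoint $n\times n$ matrices of norm at most $R$ whose law lies in $\mathcal O$.

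Let $K^{(n)}_{r,\varepsilon}(\mathcal O)$ be the least number of sets covering $\Gamma^{(n)}(\mathcal O)$ such that any two sequences in one set are, after a unitary conjugation, $\varepsilon$-close in $\|\cdot\|_2$ in their first $r$ coordinates. Then
\[
h(M)=\sup_{r,\varepsilon}\,\inf_{\mathcal O}\,\limsup_{n\to\infty}n^{-2}\log K^{(n)}_{r,\varepsilon}(\mathcal O).
\]
This does not depend on the generators. The algebra is \emph{strongly $1$-bounded} if $h(M)<\infty$.

We use the volume bound: a ball of radius $b$ in a $k$-dimensional real normed space is covered by $(1+2b/\eta)^k$ balls of radius $\eta$. It has the following consequence.

\begin{lem}\label{rank}
Let $b\geq1$, $0<\alpha<1$ and $0<\delta\leq2R$. The set $\{T\in\Mat_n:\|T\|\leq b,\ \|T\|_1\leq b\delta^2\}$ is a union of at most $\exp(C_{b,\alpha}\delta^2\log(4R/\delta)\,n^2)$ sets of $\|\cdot\|_2$-diameter at most $\alpha\delta$.
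\end{lem}

\begin{proof}
Split the singular value decomposition of $T$ at $\theta=\alpha^2/(16b)$. The lower part has $\|\cdot\|_2$-norm at most $\alpha\delta/4$. The upper part has rank at most $k=\min(n,\lfloor b\delta^2n/\theta\rfloor)$. It is thus the product of an $n\times k$ matrix and a $k\times n$ matrix, each of norm at most $\sqrt b$. The volume bound, in real dimension $4nk$, gives a net of the required size that approximates this product within $\alpha\delta/4$.
\end{proof}

\begin{thm}\label{entropy}
We have $h(M)<\infty$.
\end{thm}

\begin{proof}
Let $\alpha\in(0,1)$ be a small number depending only on $q$, to be fixed in Step 3, and put $s=\lceil\alpha^{-2}\rceil$. The constants $C$ do not depend on $\alpha$. Given $r$ and $0<\varepsilon<1$, choose $N\geq\max(r,s)$ with $N^{-1/2}\leq\alpha\varepsilon^2$. A number $\zeta>0$ will be chosen last. Constants $C_N$ may depend on $q$ and $N$, but not on $\zeta$ or $n$.

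For $N$-tuples $X,Y$ of matrices and nonempty $S\subset\{1,\dots,N\}$, put
\[
|Y|_S^2=\frac1{|S|}\sum_{j\in S}\|Y_j\|_2^2,\qquad\Phi^X_S(T)=\frac1{|S|}\sum_{j\in S}X_jTX_j .
\]
We omit $S$ when it is the whole set, and $\Phi^X_S$ acts on tuples coordinatewise. We write $O(t)$ for a tuple $Y$ with $|Y|\leq Ct$.

Let $\Gamma$ be the projection of $\Gamma^{(n)}(\mathcal O)$ to the first $N$ coordinates. By Lemma \ref{est}, we can choose $\mathcal O$ so that every $X\in\Gamma$, for every $n$, has the following properties.
\begin{enumerate}
\item[(i)] $\|\Phi^X(X_i)-qX_i\|_2\leq CN^{-1/2}$ for each $i\leq N$, and $\|\Phi^X(1)-1\|_2\leq CN^{-1/2}$.
\item[(ii)] For each $S$, the operator $\Phi^X_S$ on $L^2\Mat_n$ has at most $\zeta n^2$ singular values above $C|S|^{-1/2}$.
\item[(iii)] The $Nn\times Nn$ matrix with blocks $K^X_{ji}=X_iX_j-qX_jX_i$ has at most $\zeta n$ singular values above $C\sqrt N$.
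\end{enumerate}
For (ii) and (iii), observe that the moments of the squared singular values are polynomials in the moments of $X$. At the law of $(x_j)$ they equal the corresponding moments for the operators in Lemma \ref{est}(a) and (c).

Call a set of $N$-tuples \emph{thin} if it lies in a ball of radius $C_N$ in a real subspace of dimension at most $C_N\zeta n^2$. A thin set can be cut into $\exp(C_N\zeta n^2)$ pieces on each of which every coordinate varies by at most $N^{-1/2}$ in $\|\cdot\|_2$. We call this \emph{subdividing} it. By (ii), if $X\in\Gamma$ and $\|Y_j\|\leq2R$ for all $j$, then
\begin{equation}\label{thin}
\Phi^X_S(Y)=U+V,\qquad\|V_j\|_2\leq C|S|^{-1/2}\|Y_j\|_2,
\end{equation}
where $U$ lies in a thin set that depends only on $X$ and $S$.

Call $\mathcal S\subset\Gamma$ \emph{$\delta$-small} if any two of its elements are within $\delta$ for $|\cdot|$ after a unitary conjugation. We claim that for $\varepsilon\leq\delta\leq2R$, a $\delta$-small set is a union of at most
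\begin{equation}\label{count}
\binom Ns\exp\Big(\big(C_\alpha\delta^2\log(4R/\delta)+C_N\zeta\big)n^2\Big)
\end{equation}
sets that are $\delta/2$-small. Here $C_\alpha$ depends only on $q$ and $\alpha$. Note that $N^{-1/2}\leq\min(\delta^2,\alpha\delta)$.

\medskip\noindent\emph{Step 1. Linearization.}

Fix $A\in\mathcal S$. Replace each $X\in\mathcal S$ by a unitary conjugate nearest to $A$, and put $Z=X-A$. Then $|Z|\leq\delta$, and minimality gives $\sum_j[X_j,A_j]=0$. So $a=N^{-1}\sum_jZ_jA_j$ is self-adjoint, and
\[
\Phi^X(1)-\Phi^A(1)=2a+N^{-1}\sum_jZ_j^2 .
\]
By (i), it follows that $\|a\|_1\leq C\delta^2$.

Next expand $\Phi^X(X_i)-\Phi^A(A_i)$ in powers of $Z$. The linear part is
\[
\Phi^A(Z_i)+N^{-1}\sum_j(Z_jA_iA_j+A_jA_iZ_j),
\]
and the rest has $\|\cdot\|_1$-norm at most $C(\delta^2+\delta\|Z_i\|_2)$. Moreover
\[
N^{-1}\sum_jZ_jA_iA_j=qaA_i+L_i,\qquad\text{where }L_i=N^{-1}\sum_jZ_jK^A_{ji}.
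\]
Using (i) for both $X$ and $A$, we obtain
\[
qZ_i=\Phi^A(Z_i)+L_i+L_i^*+T_i,\qquad\|T_i\|\leq C,\qquad N^{-1}\sum_i\|T_i\|_1\leq C\delta^2 .
\]
The row $(L_i)$ is the row $(Z_j)$ multiplied by $K^A/N$. So (iii) and \eqref{thin} give
\begin{equation}\label{lin}
qZ=T+U+V,\qquad|V|\leq CN^{-1/2}\delta\leq C\alpha\delta,
\end{equation}
with $U$ in a thin set that depends only on $A$.

\medskip\noindent\emph{Step 2. Locating $s$ coordinates.}

Applying Lemma \ref{rank} to all $N$ matrices $T_i$ would cost too much, so we sample. Put $D^X_S=\Phi^X_S-\Phi^A_S$. The matrix $D^X(X_i)$ is the mean over $j$ of the matrices $X_jX_iX_j-A_jX_iA_j$, whose $\|\cdot\|_2$-norms are at most $C\|Z_j\|_2$. Hence, for a uniformly random set $S$ of $s$ indices,
\[
\mathbb E\,|D^X_S(X)-D^X(X)|^2\leq C\delta^2/s\leq C\alpha^2\delta^2.
\]
By Markov's inequality, each $X\in\mathcal S$ has a set $S$ of $s$ indices with
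\begin{equation}\label{sample}
|D^X_S(X)-D^X(X)|\leq C\alpha\delta,\qquad|V|_S\leq C\alpha\delta,\qquad\sum_{i\in S}\|T_i\|_1\leq Cs\delta^2 .
\end{equation}
Partition $\mathcal S$ according to $S$, then by subdividing the thin set in \eqref{lin}, and then by applying Lemma \ref{rank} to each $T_i$ with $i\in S$. The number of pieces has the form \eqref{count}. By \eqref{lin}, two elements $X,X'$ of the same piece satisfy
\begin{equation}\label{close}
|X-X'|_S\leq C\alpha\delta .
\end{equation}

\medskip\noindent\emph{Step 3. Recovering the other coordinates.}

Fix a piece, with its set $S$, and fix $X'$ in it. For $X$ in the same piece put $Y=X-X'$, so that $|Y|\leq2\delta$. Using (i), \eqref{sample} and \eqref{close} in turn, we get
\begin{align*}
qY&=\Phi^A(Y)+D^X(X)-D^{X'}(X')+O(\alpha\delta)\\
&=\Phi^A(Y)+D^X_S(X)-D^{X'}_S(X')+O(\alpha\delta)\\
&=\Phi^A(Y)+\Phi^{X'}_S(Y)-\Phi^A_S(Y)+O(\alpha\delta).
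\end{align*}
The three operators in the last line do not depend on $X$. By \eqref{thin} and $s^{-1/2}\leq\alpha$, the tuple $Y$ therefore lies within $C\alpha\delta$ of a fixed thin set. Subdividing that set cuts the piece into sets of diameter at most $C\alpha\delta$. Choose $\alpha$ so that this last constant satisfies $C\alpha\leq1/2$. The claim follows.

\medskip\noindent\emph{Step 4. Summing over scales.}

The set $\Gamma$ is $2R$-small. Apply the claim with $\delta=2R,R,R/2,\dots$ for as long as $\delta\geq\varepsilon$. The sum of $\delta^2\log(4R/\delta)$ over these scales is bounded independently of $\varepsilon$, and the number of scales is at most $C_N$. So $\Gamma$ is a union of at most $C_N\exp((h_0+C_N\zeta)n^2)$ sets that are $\varepsilon$-small, where $h_0<\infty$ depends only on $q$.

Finally we pass from the averaged norm to single coordinates. If $X,A\in\Gamma$ and $|X-A|\leq\varepsilon$, then (i) gives
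\[
\|q(X_i-A_i)-\Phi^A(X_i-A_i)\|_2\leq C\varepsilon\qquad\text{for each }i\leq N.
\]
By \eqref{thin}, one more subdivision yields sets on which, after conjugation, every coordinate varies by at most $C\varepsilon$. Choosing $\zeta$ small, we conclude that
\[
\limsup_{n\to\infty}n^{-2}\log K^{(n)}_{r,C\varepsilon}(\mathcal O)\leq h_0+1 .
\]
As $r$ and $\varepsilon$ were arbitrary, $h(M)\leq h_0+1$.
\end{proof}

The $q$-Gaussian algebras are Connes embeddable \cite{Sn}. We use two known sources of infinite entropy \cite{Ju07,Ha}: $h=\infty$ for an algebra with a finite generating tuple of microstates free entropy dimension greater than $1$, and for a free product of two diffuse Connes embeddable algebras.

\begin{cor}
Let $-1<p<1$ and let $K$ be a separable real Hilbert space with $\dim K\geq2$. Then $\Gamma_p(K)$ is strongly $1$-bounded if and only if $p\neq0$ and $\dim K=\infty$.
\end{cor}

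\begin{proof}
If $\dim K<\infty$, the generators have Lipschitz conjugate variables \cite{MS}, so their microstates free entropy dimension is $\dim K$ by \cite{Dab}. If $p=0$, the algebra is a free group factor. The remaining case is Theorem \ref{entropy}.
\end{proof}

\begin{cor}
The factor $M$ is not a tracial free product of two diffuse von Neumann algebras. In particular, in contrast with the case $q=0$, the generator subalgebra $\{x_1\}''$ has no diffuse free complement in $M$.
\end{cor}

\end{document}
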